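\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\HH}{\mathbb H}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Sharp transition for monotone potentials]{The sharp arithmetic transition for monotone potentials, at every phase and without regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study one-dimensional quasiperiodic Schr\"odinger operators with a monotone sampling function $f$. For nonconstant $f\in C^1[0,1]$ we prove that the Lyapunov exponent is positive at every energy, and that the spectral transition at $L(E)=\beta(\alpha)$ takes place for every phase. For almost every phase we prove the transition assuming only that $f'$ is not almost everywhere zero. When $\beta(\alpha)<\infty$, this assumption can be dropped if and only if $\alpha$ is of bounded type. The main tools are a bound on the number of quasimodes in terms of the density of states, and an obstruction to conjugating a monotone Schr\"odinger cocycle to rotations.
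\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the operators
\[
(H(x)\psi)(n)=\psi(n-1)+\psi(n+1)+f(x+n\alpha)\psi(n)
\]
on $\ell^2(\Z)$, with irrational frequency $\alpha$, phase $x$, and monotone sampling function $f$. By \emph{monotone} we mean that $f$ is $1$-periodic, right-continuous, nondecreasing on $[0,1)$, and satisfies $\int_0^1\log(1+|f|)<\infty$. Unbounded $f$ are allowed. If $f(0)=-\infty$, the phases in $\Z+\alpha\Z$ are excluded throughout.

Let $L(E)$ be the Lyapunov exponent, let $q_k$ be the continued fraction denominators of $\alpha$, and put
\[
\beta(\alpha)=\limsup_{k\to\infty}\frac{\log q_{k+1}}{q_k}.
\]
Call $H(x)$ \emph{localized on} a Borel set if the corresponding spectral subspace is spanned by exponentially decaying eigenfunctions. We say that $H(x)$ has the \emph{sharp arithmetic transition} if it is localized on $\{L>\beta(\alpha)\}$ and purely singular continuous on $\{L<\beta(\alpha)\}$. Such a transition was first found in the Maryland and almost Mathieu models; see \cite{AYZ,JL1,JL2}.

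The nonperturbative theory of monotone potentials began with \emph{anti-Lipschitz} functions, those with $f(y)-f(x)\ge\gamma(y-x)$ for $0\le x<y<1$ and some $\gamma>0$. For these, Jitomirskaya and Kachkovskiy proved localization at Diophantine frequencies \cite{JK1,Kach}, and then the sharp transition for almost every phase \cite{JK2,JK3}. H\"older lower bounds on the increments have been treated at large coupling \cite{Cao,KPS}. Recently Jitomirskaya, Levi and Stoiber \cite{JLS} allowed flat pieces. They obtained the transition, for almost every phase, for bounded nonconstant $C^1$ functions. They also treated bounded piecewise absolutely continuous $f$ that have $f'\ge\gamma>0$ on an interval and no two discontinuities on one orbit.

Two kinds of restriction remain. The first is the regularity of $f$. The second is the exceptional set of phases, which has two sources. Except at large coupling, $L(E)>0$ was known only for almost every $E$ \cite{DK,SS}; this is the form used in \cite{JK2,JLS,JSt}. Moreover, the jump of $f$ spoils the repetitions needed in Gordon's argument. Our first result removes the exceptional phases.

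\begin{theorem}\label{thm:C1}
Let $f$ be monotone and nonconstant, and suppose that $f|_{[0,1)}$ extends to a $C^1$ function on $[0,1]$. Then for every irrational $\alpha$ we have $\inf_{E\in\R}L(E)>0$, and $H(x)$ has the sharp arithmetic transition for every $x$.
\end{theorem}

\begin{remark}
\begin{enumerate}
\item The proof only needs $f$ to be Lipschitz on $[0,1)$, with $f'\ge\gamma>0$ a.e.\ on some interval.
\item As far as we know, both conclusions are new already for the sawtooth $f(x)=\lambda\{x\}$ with small $\lambda$.
\item The almost Mathieu and Maryland models do have exceptional phases, at which the transition moves \cite{JSi,JL1,Liu2}.
\end{enumerate}
\end{remark}

For almost every phase no regularity is needed. Call a monotone $f$ \emph{nonsingular} if $f'>0$ on a set of positive measure. Let $\nu$ be the density of states measure and $N$ its distribution function.

\begin{theorem}\label{thm:ae}
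Let $f$ be monotone and nonsingular, and let $\alpha$ be irrational. Then $\nu$ is absolutely continuous, $L(E)>0$ for almost every $E$, and $H(x)$ has the sharp arithmetic transition for almost every $x$.
\end{theorem}

Here $f$ may be unbounded, may have a singular continuous part, and may have infinitely many jumps on one orbit. The set $\{f'>0\}$ may be nowhere dense. If $f'$ is bounded away from zero on an interval, localization holds at every phase.

\begin{theorem}\label{thm:interval}
Let $f$ be monotone with $f'\ge\gamma>0$ a.e.\ on some interval, and let $\alpha$ be irrational. There is a finite set $X\subset\R$ with the following properties.
\begin{enumerate}
\item On $\R\setminus X$, the function $N$ is locally Lipschitz and $L>0$.
\item For every $x$, $H(x)$ is localized on $\{L>\beta(\alpha)\}$ and has no eigenvalue in $X$.
\item $X$ is empty if $f$ is anti-Lipschitz, or if no orbit contains two discontinuities of $f$.
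\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor}
Let $\beta(\alpha)=0$. Then $H(x)$ is localized on $\R$ for almost every $x$ under the hypotheses of Theorem~\ref{thm:ae}, and for every $x$ under those of Theorem~\ref{thm:interval}.
\end{corollary}

Theorems \ref{thm:ae} and \ref{thm:interval} contain the results of \cite{JLS} on monotone functions. One would like to drop nonsingularity as well. The next theorem says exactly when this is possible. Recall that $\alpha$ is of \emph{bounded type} if $q_{k+1}/q_k$ is bounded.

\begin{theorem}\label{thm:all}
\begin{enumerate}
\item If $\alpha$ is of bounded type, then $H(x)$ is localized on $\{L>0\}$ for every monotone $f$ and every $x$.
\item If $\alpha$ is not of bounded type, then for every $M>0$ there is a bounded $f$, continuous and strictly increasing on $[0,1)$, such that $L\ge M$ on $\R$ and $H(x)$ is purely singular continuous for almost every $x$.
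\item If $\alpha$ is not of bounded type, there are a nonconstant monotone $f$, Lipschitz on $[0,1)$, and a phase $x_0$ such that $H(x_0)$ has no eigenvalues.
\end{enumerate}
\end{theorem}

By (2), for almost every $\alpha$ the sharp transition fails for some monotone $f$. By (3), the first assertion of Corollary~\ref{cor} does not extend to every phase. We do not treat the critical set $\{L=\beta(\alpha)\}$, or the non-monotone perturbations considered in \cite{JLS}.

The proofs rest on two propositions about a single energy. Put
\begin{gather*}
\nu_E(\delta)=\nu([E-\delta,E+\delta]),\\
\beta_*(E)=\inf\bigl\{\mu>0:\ \nu_E(e^{-\mu q_k})<\|q_k\alpha\|\text{ for all large }k\bigr\},
\end{gather*}
where $\|\cdot\|$ is the distance to $\Z$ and $\inf\emptyset=\infty$. Call $E$ a \emph{Lipschitz point} if $\nu_E(\delta)=O(\delta)$ as $\delta\to0$. At such a point $\beta_*(E)\le\beta(\alpha)$.

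\begin{proposition}\label{prop:loc}
Let $f$ be any monotone function and let $L(E)>\beta_*(E)$. Then for every $x$, every polynomially bounded solution of $H(x)\psi=E\psi$ satisfies
\[
\limsup_{|n|\to\infty}\frac{\log|\psi(n)|}{|n|}\le-\bigl(L(E)-\beta_*(E)\bigr).
\]
\end{proposition}

\begin{proposition}\label{prop:pos}
If $f$ is monotone and nonsingular, then $L(E)>0$ at every Lipschitz point $E$.
\end{proposition}

We do not know whether $\beta_*(E)$ is the exact threshold for bounded singular $f$.

The proofs in \cite{JK2,JLS} need a lower bound on the slope of every finite-volume eigenvalue branch. We use only the measure $\nu$. The link is Lemma~\ref{lem:count}: two independent approximate eigenfunctions of accuracy $\delta$, in a window of length $q_{k+1}$, force $\nu_E(\delta)\ge\|q_k\alpha\|$. A solution that does not decay has distant peaks, and these supply two such functions. For Proposition~\ref{prop:pos}, an argument from Kotani theory shows that $L(E)=0$ would make the cocycle measurably conjugate to rotations. A small shift of the phase would then change the rotation number. Indeed, the increase of $f$ turns solutions in one direction, and the single downward jump cannot turn them back.

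Section~\ref{sec:setting} contains the preliminaries and the counting lemma. Proposition~\ref{prop:loc} is proved in Section~\ref{sec:loc}, the regularity of $\nu$ in Section~\ref{sec:dos}, and Proposition~\ref{prop:pos} in Section~\ref{sec:pos}. Section~\ref{sec:gordon} gives a Gordon argument valid at every phase. The theorems are deduced in Section~\ref{sec:proofs}, and the determinant estimates are in the appendix.

\section{Setting and assumptions}\label{sec:setting}

Throughout, $f$ is monotone and $\alpha$ is irrational.

\subsection{Notation}
A \emph{denominator} is one of the numbers $q_k$. We recall that
\begin{equation}\label{eq:cf}
\min_{0<i<q_{k+1}}\|i\alpha\|=\|q_k\alpha\|,\qquad \frac1{2q_{k+1}}<\|q_k\alpha\|<\frac1{q_{k+1}}.
\end{equation}
For an integer interval $I$, let $|I|$ be its cardinality and $H_I(x)$ the Dirichlet restriction of $H(x)$. Put $H_n(x)=H_{[0,n-1]}(x)$, and let $N_n(x,t)$ count its eigenvalues in $(-\infty,t]$. When $x$ and $E$ are fixed we write $H=H(x)$, $V(n)=f(x+n\alpha)$, and
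\[
A(x)=\begin{pmatrix}E-f(x)&-1\\1&0\end{pmatrix},\quad
A_{[a,b]}=A(x+b\alpha)\cdots A(x+a\alpha),\quad
\vec u(n)=\begin{pmatrix}u(n)\\u(n-1)\end{pmatrix}.
\]
Solutions of $Hu=Eu$ satisfy $A_{[a,b]}\vec u(a)=\vec u(b+1)$. The upper half-plane is $\HH$.

\subsection{Integrated density of states and Lyapunov exponent}
Let $\nu^x$ be the spectral measure of $H(x)$ and $\delta_0$, so that $\nu=\int_0^1\nu^x\,dx$. We use the following standard facts \cite{CL,PF}.
\begin{itemize}
\item $\nu$ has no atoms, and for a.e.\ $x$ we have $N_n(x,t)/n\to N(t)$ for all $t$.
\item (Thouless) $0\le L(z)=\int\log|z-t|\,d\nu(t)$ for every $z\in\mathbb C$.
\item (Schnol) The spectral measures of $H(x)$ are carried by the energies that admit a nonzero polynomially bounded solution.
\item (Ishii--Pastur) For a.e.\ $x$, $H(x)$ has no absolutely continuous spectrum in $\{L>0\}$.
\end{itemize}
By the Thouless formula $\int_0^1\nu_E(s)\,ds/s<\infty$ for every $E$. Hence, for each $\eta>0$,
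\begin{equation}\label{eq:logH}
\nu_E(e^{-\eta q})=o(1/q)\qquad(q\to\infty).
\end{equation}

For $\mathbf y\in\R^n$, let $J(\mathbf y)$ be the Jacobi matrix with diagonal $f(y_0),\dots,f(y_{n-1})$ and off-diagonal entries $1$. Put
\[
\mathcal N(\mathbf y,t)=\#\{\text{eigenvalues of }J(\mathbf y)\text{ in }(-\infty,t]\}-\sum_j\lfloor y_j\rfloor,
\]
and write $\mathcal N_n(x,t)$ for its value at $y_j=x+j\alpha$. The following form of interlacing goes back to \cite{JK1,JK2}.

\begin{lemma}\label{lem:mono}
$\mathcal N(\mathbf y,t)$ is nonincreasing in each $y_j$. Moreover, $N_n(x,t)/n\to N(t)$ uniformly in $x$ and $t$.
\end{lemma}

\begin{proof}
Increase $y_j$. If $\lfloor y_j\rfloor$ is unchanged, the matrix does not decrease. Otherwise $\lfloor y_j\rfloor$ grows by at least one, while the perturbation has rank at most one. This proves the first claim.

By unique ergodicity, for $0\le\theta\le1$,
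\begin{equation}\label{eq:wrap}
\sum_{j=0}^{n-1}\bigl(\lfloor x+\theta+j\alpha\rfloor-\lfloor x+j\alpha\rfloor\bigr)=n\theta+o(n)
\end{equation}
uniformly in $x$ and $\theta$. Thus $N_n(x+\theta,t)\le N_n(x,t)+n\theta+o(n)$. Choose a finite $\eps$-dense set of phases at which $N_n/n\to N$. There the convergence is uniform in $t$, since $N$ is continuous. Comparing $x$ with its two neighbors in this set proves the second claim.
\end{proof}

\subsection{Quasimodes and transfer matrices}
A \emph{$\delta$-quasimode} is a finitely supported $w\ne0$ with $\|(H-E)w\|\le\delta\|w\|$.

\begin{lemma}[Counting lemma]\label{lem:count}
Let $|I|\le q_{k+1}$. Let $W$ be a linear space of sequences that are supported in $I$ and vanish at its endpoints. If all nonzero elements of $W$ are $\delta$-quasimodes, then
\[
(\dim W-1)\,\|q_k\alpha\|\le\nu_E(\delta).
\]
In particular, if $|I|\le q$ for a denominator $q>1$, then $\dim W\le1+2q\,\nu_E(\delta)$.
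\end{lemma}

\begin{proof}
Put $\theta=\|q_k\alpha\|$, and let $s_t$ be the fractional part of $-t\alpha$. For large $n$, let $\mathcal T$ be the set of integers $t$ with $s_t<\theta$ and $t+I\subset[0,n-1]$. Then $\#\mathcal T=n\theta+o(n)$. By \eqref{eq:cf}, distinct elements of $\mathcal T$ are at least $q_{k+1}$ apart, so the intervals $t+I$ are disjoint. Define
\[
y_j=\begin{cases}x+j\alpha+s_t,&j\in t+I,\ t\in\mathcal T,\\ x+j\alpha,&\text{otherwise.}\end{cases}
\]
Then $f(y_{t+i})=V(i)$ for $t\in\mathcal T$ and $i\in I$. The translates of $W$ by $t\in\mathcal T$ have disjoint supports, and so do their images under $J(\mathbf y)-E$. Hence $J(\mathbf y)$ has at least $\#\mathcal T\dim W$ eigenvalues in $[E-\delta,E+\delta]$.

Since $x+j\alpha\le y_j\le x+\theta+j\alpha$, Lemma~\ref{lem:mono} and \eqref{eq:wrap} give, for $\delta'>\delta$,
\begin{align*}
\#\mathcal T\dim W&\le\mathcal N(\mathbf y,E+\delta)-\mathcal N(\mathbf y,E-\delta')\\
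&\le\mathcal N_n(x,E+\delta)-\mathcal N_n(x+\theta,E-\delta')\\
&=n\bigl(N(E+\delta)-N(E-\delta')+\theta\bigr)+o(n).
\end{align*}
Divide by $n$, let $n\to\infty$, and then let $\delta'\downarrow\delta$.
\end{proof}

Where there are no quasimodes, transfer matrices have nearly maximal norm. The next lemma is proved in the appendix.

\begin{lemma}\label{lem:ldt}
Fix $E\in\R$ and $\eps>0$. There are $\Gamma,C,\eta>0$ such that, with
\[
T(I)=\sum_{n\in I}\log^+\frac{|V(n)-E|}{\Gamma},
\]
the following hold for all $x$ and all intervals $I$.
\begin{enumerate}
\item[(a)] $\log\|A_I\|\le T(I)+(L(E)+\eps)|I|+C$.
\item[(b)] If $q\ge C$ is a denominator, $2\le|I|\le q$, and $I$ supports no $e^{-\eta q}$-quasimode, then $\log\|A_I\|\ge T(I)+L(E)|I|-\eps q$.
\end{enumerate}
If $f$ is bounded, $\Gamma$ can be chosen so that $T=0$.
\end{lemma}

\section{Proof of Proposition~\ref{prop:loc}}\label{sec:loc}

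We may assume that $\psi$ is real and nonzero. Write $L=L(E)$, and fix $\mu\in(\beta_*(E),L)$ and $\kappa\in(0,L-\mu)$. Call $m\in\Z$ a \emph{peak} if
\[
\|\vec\psi(n)\|\le e^{\kappa|n-m|}\|\vec\psi(m)\|\qquad\text{for all }n.
\]
This is a variant of the local maxima of \cite{JL2}. Given $n_0$, the function $n\mapsto e^{-\kappa|n-n_0|}\|\vec\psi(n)\|$ attains its maximum at some $m$. By the triangle inequality $m$ is a peak, and
\[
\|\vec\psi(n_0)\|\le e^{-\kappa|n_0-m|}\|\vec\psi(m)\|.
\]
It therefore suffices to show that there are only finitely many peaks.

\begin{lemma}\label{lem:rough}
For each $\tau\in(0,1/10)$ there is $\eta>0$ with the following property. For all large denominators $q$ and all peaks $m$, the interval $R=[m-\rho,m+\rho-1]$, where $\rho=\lfloor\tau q\rfloor$, supports an $e^{-\eta q}$-quasimode.
\end{lemma}

\begin{proof}
For $B_1,B_2\in SL_2(\R)$ and $v\in\R^2$ we have
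\[
\|B_2B_1\|\,\|v\|\le\|B_2\|\,\|B_1^{-1}v\|+\|B_1\|\,\|B_2v\|.
\]
To see this, choose unit vectors $e,e'$ with $\|B_2B_1\|=\det(p,r)$, where $p=B_2^{-1}e'$ and $r=B_1e$. Then use the identity $\det(p,r)v=\det(v,r)p+\det(p,v)r$.

Apply this to $v=\vec\psi(m)$ and the transfer matrices over the two halves of $R$. Lemma~\ref{lem:ldt}(a) with $\eps=\tau(L-\kappa)/4$ gives
\[
\log\|A_R\|\le T(R)+(L+\kappa+\eps)\rho+C+\log2.
\]
For large $q$ this is less than $T(R)+2L\rho-\eps q$. The claim follows from Lemma~\ref{lem:ldt}(b).
\end{proof}

Now fix $\tau\in(0,1/10)$ with $3L\tau<L-\kappa-\mu$, and again put $\rho=\lfloor\tau q\rfloor$.

\begin{lemma}\label{lem:sharp}
For all large denominators $q$ and all peaks $m$, there is a sequence $w_m$ supported in $[m-q+\rho+2,\,m+q-\rho-3]$ with
\[
\|\vec w_m(m)\|=1,\qquad\|(H-E)w_m\|\le\tfrac12e^{-\mu q}.
\]
\end{lemma}

\begin{proof}
Normalize $\|\vec\psi(m)\|=1$, and let $I=[a,b]=[m+\rho+2,\,m+q-\rho-3]$. Take $\eta>0$ small enough for Lemma~\ref{lem:rough} and for Lemma~\ref{lem:ldt} with $\eps=L\tau$.

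Suppose that $I$ supports an $e^{-\eta q}$-quasimode. It is orthogonal to the one in $R$, and so are their images under $H-E$. They span a two-dimensional space of $e^{-\eta q}$-quasimodes inside $[m-\rho-1,b+1]$, an interval with $q$ points. Lemma~\ref{lem:count} gives $2q\,\nu_E(e^{-\eta q})\ge1$, which contradicts \eqref{eq:logH} for large $q$. So Lemma~\ref{lem:ldt}(b) applies to $I$, and
\[
\|A_I\|\ge e^{L(1-3\tau)q-4L}.
\]

Let $e$ be a unit vector with $\|A_Ie\|=\|A_I\|^{-1}$. Let $u$ be the solution for which $\vec u(a)$ is the orthogonal projection of $\vec\psi(a)$ onto $e$. Since $m$ is a peak,
\[
\|\vec\psi(a)-\vec u(a)\|=|\det(\vec\psi(b+1),A_Ie)|\le\frac{e^{\kappa q}}{\|A_I\|},
\qquad
\|\vec u(b+1)\|\le\frac{e^{\kappa q}}{\|A_I\|}.
\]
Put $w_m=\psi$ on $[m,a-1]$, $w_m=u$ on $I$, and $w_m=0$ to the right of $b$. Define $w_m$ to the left of $m$ by the mirror construction about $m-\frac12$.

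On the right, $(H-E)w_m$ vanishes except at $a-1,a,b,b+1$. Up to sign, its values there are the components of the two vectors just estimated. The left side is the same. Hence
\[
\|(H-E)w_m\|\le4e^{4L}e^{-(L-\kappa-3L\tau)q},
\]
which is at most $\frac12e^{-\mu q}$ for large $q$.
\end{proof}

Suppose now that $m<m'$ are peaks and that $D=m'-m$ is large. Choose $k$ with
\[
(1-\tau)q_k\le D<(1-\tau)q_{k+1}.
\]

\textbf{Case 1: $2q_k\le\tau q_{k+1}$.} Use Lemma~\ref{lem:sharp} with $q=q_k$. Since $D>q-\rho-1$, the sequence $w_m$ vanishes at $m'-1$ and $m'$, and $w_{m'}$ vanishes at $m-1$ and $m$. Hence $\|cw_m+c'w_{m'}\|^2\ge|c|^2+|c'|^2$. So $w_m$ and $w_{m'}$ span a two-dimensional space of $e^{-\mu q_k}$-quasimodes. It lies inside $[m-q_k,m'+q_k]$, which has at most $q_{k+1}$ points. Lemma~\ref{lem:count} gives $\|q_k\alpha\|\le\nu_E(e^{-\mu q_k})$. For large $k$ this contradicts $\mu>\beta_*(E)$.

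\textbf{Case 2: $2q_k>\tau q_{k+1}$.} Use Lemma~\ref{lem:rough} at $m$ and $m'$, with $q=q_k$ and with $\tau/3$ in place of $\tau$. The two quasimodes have well separated supports. They lie inside an interval with at most $D+\frac23\tau q_k+2\le q_{k+1}$ points. Therefore
\[
\frac{\tau}{4q_k}<\|q_k\alpha\|\le\nu_E(e^{-\eta q_k}),
\]
which contradicts \eqref{eq:logH} for large $k$.

Thus the distance between peaks is bounded, and the proof is complete.\qed

\section{Regularity of the density of states}\label{sec:dos}

\subsection{The Hellmann--Feynman formula}
We begin with a version of Birman--Solomyak spectral averaging \cite{BS}.

\begin{lemma}\label{lem:avg}
For every Borel set $B$ we have $\int_0^1f'(x)\,\nu^x(B)\,dx\le\operatorname{Leb}(B)$.
\end{lemma}

\begin{proof}
Let $g\ge0$ be continuous with compact support, and put $\Phi(x)=\int g(t)\mathcal N_n(x,t)\,dt$. By Lemma~\ref{lem:mono}, $\Phi$ is nonincreasing. It drops by $n\int g$ over each period, so $\int_0^1(-\Phi')\le n\int g$.

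The eigenvalues $\lambda_i(x)$ of $H_n(x)$ are simple. For a.e.\ $x$ the Hellmann--Feynman formula gives
\[
-\Phi'(x)=\sum_ig(\lambda_i(x))\lambda_i'(x)=\sum_{j=0}^{n-1}f'(x+j\alpha)\langle\delta_j,g(H_n(x))\delta_j\rangle.
\]
After a change of variable in each term,
\[
\int_0^1f'(x)\,\frac1n\sum_{j=0}^{n-1}\langle\delta_0,g(H_{[-j,n-1-j]}(x))\delta_0\rangle\,dx\le\int g.
\]
By strong resolvent convergence, the average over $j$ tends to $\int g\,d\nu^x$. Fatou's lemma gives $\int f'(x)\int g\,d\nu^x\,dx\le\int g$ for all such $g$, which proves the lemma.
\end{proof}

\subsection{Mass transfer}
As in \cite{JLS}, spectral mass must now be moved to the sites where $f'>0$. For $k\ge1$, the three-term recursion gives
\begin{equation}\label{eq:rec}
\delta_k=p_k(x,H(x))\delta_1-r_k(x,H(x))\delta_0,\qquad p_k(x,t)=\det\bigl(t-H_{[1,k-1]}(x)\bigr).
\end{equation}
Here $p_1=1$, and $r_k$ is a polynomial in $t$ and $V(1),\dots,V(k-1)$. Likewise, solutions satisfy $u(k)=p_k(x,E)u(1)-r_k(x,E)u(0)$.

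\begin{proposition}\label{prop:ac}
If $f$ is nonsingular, then $\nu$ is absolutely continuous.
\end{proposition}

\begin{proof}
Let $S=\{f'>0\}$, and choose $k\ge1$ such that $S'=S\cap(S-k\alpha)$ has positive measure. Let $Z$ be a Borel set of Lebesgue measure zero. By Lemma~\ref{lem:avg}, for a.e.\ $y\in S'$ the spectral projection $\chi_Z(H(y))$ annihilates $\delta_0$ and $\delta_k$. The pair $\delta_0,\delta_1$ is cyclic. So by \eqref{eq:rec}, the part of $H(y)$ in $Z$ is carried by the zeros of $p_k(y,\cdot)$.

Almost every orbit contains infinitely many such $y$, and the operators along an orbit are unitarily equivalent. Hence, for a.e.\ $x$, the part of $H(x)$ in $Z$ is carried by
\[
Y=\{t:\ p_k(y,t)=0\text{ for infinitely many }y\in\T\}.
\]
Each eigenvalue of $H_{[1,k-1]}(y)$ is a monotone function of $y$ on each of finitely many arcs. A monotone function takes only countably many values more than once. So $Y$ is countable. Since $\nu$ has no atoms, $\nu(Z)=\nu(Z\cap Y)=0$.
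\end{proof}

For the rest of this section, assume that $f'\ge\gamma>0$ a.e.\ on an open interval $G\subset(0,1)$. Define
\[
X=\{E:\ p_k(y,E)=0\text{ for all }k\ge1\text{ and all phases }y\in G\cap(G-k\alpha)\}.
\]
This set is finite, because each $p_k(y,\cdot)$ is monic.

\begin{proposition}\label{prop:lip}
$N$ is Lipschitz in a neighborhood of each $E\notin X$.
\end{proposition}

\begin{proof}
By right-continuity, there are $k\ge1$, an arc $G'\subset G\cap(G-k\alpha)$ and a bounded neighborhood $U$ of $E$ such that $1/p_k$ and $r_k$ are bounded on $G'\times U$. For Borel $B\subset U$ and $y\in G'$, \eqref{eq:rec} gives
\[
\|\chi_B(H(y))\delta_0\|^2+\|\chi_B(H(y))\delta_1\|^2\le C\bigl(\nu^y(B)+\nu^{y+k\alpha}(B)\bigr).
\]

There is $K$ such that, for every $x$, we have $x+j\alpha\in G'$ for some $j\in[0,K]$ and also for some $j\in[-K,-1]$. The recursion expresses $\delta_0$ as a combination of $\delta_j$ and $\delta_{j+1}$, with coefficients that are polynomials in $H(x)$. It uses only $V(1),\dots,V(j)$ in the first case, and only $V(j+1),\dots,V(-1)$ in the second. At most one of the points $x+n\alpha$, $|n|\le K$, lies in a small fixed neighborhood of $\Z$. So in one of the two cases the coefficients are bounded on $U$, uniformly in $x$. Thus
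\[
\nu^x(B)\le C\sum_{|j|\le K+k}\chi_G(x+j\alpha)\,\nu^{x+j\alpha}(B).
\]
Integrating and using Lemma~\ref{lem:avg}, we obtain $\nu(B)\le C\gamma^{-1}\operatorname{Leb}(B)$.
\end{proof}

\subsection{Common Dirichlet eigenvalues}
The points of $X$ are the common Dirichlet eigenvalues studied in \cite{JLS}. The next proposition shows that they are harmless when they occur. Its second assertion is essentially the unique continuation principle of \cite{JLS}, with a proof that avoids return words.

\begin{proposition}\label{prop:exc}
No point of $X$ is an eigenvalue of any $H(x)$. If no orbit contains two discontinuities of $f$, then $X=\emptyset$.
\end{proposition}

\begin{proof}
Let $E\in X$. For each $y$ there is a nonzero solution $u_y$ of $H(y)u=Eu$, unique up to a factor, that vanishes at every $n$ with $y+n\alpha\in G$. Put
\[
\xi(y)=\R\,\vec u_y(0),\qquad\phi(y)=\log\frac{\|\vec u_y(1)\|}{\|\vec u_y(0)\|}.
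\]

We claim that $\xi$ and $\phi$ are step functions. Cover $\T$ by finitely many arcs, on each of which $y-i\alpha\in G$ and $y+j\alpha\in G$ for fixed $i,j\ge1$. On such an arc, $u_y$ restricts to an eigenvector of $h(y)=H_{[-i+1,j-1]}(y)$ with eigenvalue $E$. After finitely many cuts, $h(y)$ is nondecreasing on each arc. The position of $E$ in the ordered list of eigenvalues is then monotone in $y$, so after finitely many more cuts it is constant.

Now we argue as in \cite[Section 4.4]{JLS}. For $y<y'$ in one arc, this eigenvalue is constant along the segment from $h(y)$ to $h(y')$. By the Hellmann--Feynman formula, $\langle u_y,(h(y')-h(y))u_y\rangle=0$. Since $h(y')-h(y)\ge0$, it follows that $h(y')u_y=Eu_y$. So $u_{y'}$ is proportional to $u_y$ on $[-i,j]$, which proves the claim.

The Denjoy--Koksma inequality for $\phi$ now gives
\[
\log\|\vec u_x(\pm q_k)\|=\pm q_k\int\phi+O(1).
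\]
Thus $\|\vec u_x\|$ is bounded above along one of the sequences $q_k$, $-q_k$, and is bounded away from zero along the other. By the first property, any $\ell^2$ solution has zero Wronskian with $u_x$, so it is a multiple of $u_x$. By the second property it is zero.

For the last assertion, let $e=\R(0,1)^T$, and note that
\[
\xi(y)=A_{[-i,-1]}(y)\,e=A_{[0,j-1]}(y)^{-1}e.
\]
The two expressions involve disjoint parts of the orbit of $y$. If no orbit contains two discontinuities, then at each point of $\T$ one of the expressions is continuous. So the step function $\xi$ is constant, and it equals $e$ because it does so on $G$. Then $u_y(0)=u_y(1)=0$, which is impossible.
\end{proof}

\section{Positivity of the Lyapunov exponent}\label{sec:pos}

An \emph{invariant section} at $E$ is a measurable map $m:\T\to\HH$ with
\begin{equation}\label{eq:inv}
m(x+\alpha)=E-f(x)-\frac1{m(x)}\qquad\text{for a.e. }x.
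\end{equation}
Proposition~\ref{prop:pos} follows from the next two lemmas. The first is a version, at a single energy, of a familiar step in Kotani theory; compare \cite{AK,DS,Sim}.

\begin{lemma}\label{lem:kotani}
If $E$ is a Lipschitz point and $L(E)=0$, then there is an invariant section at $E$.
\end{lemma}

\begin{proof}
We have $\nu_E(s)\le Cs$ for all $s>0$. By the Thouless formula,
\[
L(E+i\eps)=L(E+i\eps)-L(E)=\int_0^\infty\frac{\eps^2\,\nu_E(s)}{s(s^2+\eps^2)}\,ds\le C\eps.
\]
Let $m_\eps(x)=u(0)/u(-1)$, where $u$ solves $H(x)u=(E+i\eps)u$ and is $\ell^2$ at $-\infty$. It is standard that $m_\eps$ satisfies \eqref{eq:inv} with $E+i\eps$ in place of $E$, that $\eps\le\im m_\eps\le\eps+\eps^{-1}$, and that $\int\log|m_\eps|=L(E+i\eps)$. Put
\[
c_\eps(x)=1-\frac{\eps}{\im m_\eps(x+\alpha)}=\frac{\im m_\eps(x)}{|m_\eps(x)|^2\im m_\eps(x+\alpha)}\in(0,1).
\]
Integrating $1-c_\eps\le-\log c_\eps$ gives
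\[
\int_0^1\frac{dx}{\im m_\eps}\le\frac{2L(E+i\eps)}{\eps}\le C.
\]

The positive matrices of determinant one are parametrized by
\[
Q(w)=\frac1{\im w}\begin{pmatrix}|w|^2&\re w\\ \re w&1\end{pmatrix},\qquad w\in\HH,
\]
and $A(x)Q(w)A(x)^T=Q(E-f(x)-1/w)$. Let $Q_\eps=c_\eps Q(m_\eps)$. Its trace is at most $1/\im m_\eps(x+\alpha)+1/\im m_\eps(x)$, so the family $Q_\eps$ is bounded in $L^1$. A direct computation shows that $A(x)Q_\eps(x)A(x)^T$ and $Q(m_\eps(x+\alpha))$ differ only in the upper left entry, and there by at most $2\eps$.

Take $\eps=2^{-j}$. By the Borel--Cantelli lemma, for a.e.\ $x$ and all large $j$ we have $\|Q_\eps(x)\|\le j^2$ and $1-c_\eps(x)\le j^22^{-j}$. Therefore, almost everywhere,
\[
Q_\eps(x+\alpha)-A(x)Q_\eps(x)A(x)^T\to0,\qquad\det Q_\eps(x)\to1.
\]
By Koml\'os' theorem \cite{Kom}, every $L^1$-bounded sequence has a subsequence whose Ces\`aro means converge a.e.\ to an integrable function. Let $Q_*$ be such a limit of the $Q_\eps$. Then $Q_*(x+\alpha)=A(x)Q_*(x)A(x)^T$. Also $\det Q_*\ge1$, because $\sqrt{\det}$ is concave on positive $2\times2$ matrices. The function $m$ defined by $Q(m)=Q_*/\sqrt{\det Q_*}$ satisfies \eqref{eq:inv}.
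\end{proof}

\begin{lemma}\label{lem:nosection}
If $f$ is nonsingular, there is no invariant section at any $E\in\R$.
\end{lemma}

\begin{proof}
Suppose that $m$ is one. Let $q$ be a large denominator, and put $\theta=1/(2q)$ and
\[
\tilde m(x)=m(x+\theta),\quad\Delta(x)=f(x+\theta)-f(x),\quad D=m-\overline{\tilde m},\quad r=\frac{|m-\tilde m|}{|D|}.
\]
Then $D\in\HH$ and $r<1$. Translation is continuous in measure, so $\int r\to0$ as $q\to\infty$. Outside the arc $J=[-\theta,0)$ we have $\Delta\ge0$. Taking arguments in $(0,\pi)$, define
\[
\vartheta(x)=\arg\bigl(D(x+\alpha)-\Delta(x)\bigr)-\arg D(x+\alpha).
\]
Note that $\vartheta\ge0$ outside $J$.

\emph{Step 1: the mean of $\vartheta$ is zero.} By \eqref{eq:inv},
\[
D(x+\alpha)-\Delta(x)=\frac{D(x)}{m(x)\overline{\tilde m(x)}}.
\]
The argument of the right side is $\arg D-\arg m+\arg\tilde m$. No multiple of $2\pi$ appears, since this formula is correct when $m=\tilde m$ and $\HH^2$ is connected. Translation invariance of Lebesgue measure gives $\int\vartheta=0$.

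\emph{Step 2: the gain where $f$ increases.} Choose $\gamma>0$ and a compact $K\subset\HH$ such that the set $\{x:f'(x)>\gamma,\ m(x+\alpha)\in K\}$ has positive measure, say $4a$. For large $q$, it has a subset of measure at least $3a$ on which $\Delta(x)\ge\gamma\theta$ and $r(x+\alpha)\le1/2$. There $D(x+\alpha)$ stays in a fixed compact subset of $\HH$. Hence $\vartheta\ge c\theta$ on a set of measure at least $3a$, with $c>0$ independent of $q$.

\emph{Step 3: the loss at the jump.} We claim that for a.e.\ $x\in J$ and all $1\le l<q$,
\begin{equation}\label{eq:loss}
\sum_{n=-l}^{l-1}\vartheta(x+n\alpha)\ge-\frac\pi2\bigl(r(x-l\alpha)+r(x+l\alpha)\bigr).
\end{equation}
Write $m_n=m(x+n\alpha)$, and define $\tilde m_n$ and $\Delta_n$ in the same way. By \eqref{eq:cf}, $\Delta_n\ge0$ for $0<|n|<q$. Let $\psi$ and $\varphi$ be complex solutions for $H(x)$ and $H(x+\theta)$, with $\psi(n)/\psi(n-1)=m_n$ and $\varphi(n)/\varphi(n-1)=\tilde m_n$. For any solution $v$ of $H(x+\theta)v=Ev$, put
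\[
W_v(n)=\psi(n)v(n-1)-\psi(n-1)v(n).
\]
Then $W_v(n+1)-W_v(n)=\Delta_n\psi(n)v(n)$. Extend $W_v$ to real times by linear interpolation. For $0\le s\le1$ this gives
\[
W_v(n+s)=\psi(n)\bigl(\zeta v(n)-v(n+1)\bigr),\qquad\zeta=m_{n+1}-(1-s)\Delta_n\in\HH.
\]
Three facts can be read off from this formula.
\begin{itemize}
\item The argument of $W_{\bar\varphi}$ changes by $-\vartheta(x+n\alpha)$ over $[n,n+1]$.
\item At all times $|W_\varphi|<|W_{\bar\varphi}|$, and at time $n$ the ratio is $r(x+n\alpha)$.
\item If $v\ne0$ is real, then $W_v$ never vanishes. Its argument is nonincreasing on $[n,n+1]$ if $\Delta_n\ge0$, and is constant there if $v(n)=0$.
\end{itemize}
Choose a real $v=b\varphi+\bar b\bar\varphi\ne0$ with $v(0)=0$. Then $\arg W_v$ is nonincreasing on all of $[-l,l]$. On the other hand, $W_v=\bar b\,W_{\bar\varphi}\,(1+\omega)$ with $|\omega|=|W_\varphi/W_{\bar\varphi}|<1$. Since $|\arg(1+\omega)|\le\frac\pi2|\omega|$, we obtain \eqref{eq:loss}.

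\emph{Step 4: conclusion.} Let $M=\lfloor aq\rfloor$; note that $a\le1/4$. The arcs $J+n\alpha$, $|n|\le M$, are disjoint. Integrate \eqref{eq:loss} over $J$ and average over $1\le l\le M$. For some such $l$, the set $\Omega=\bigcup_{-l\le n<l}(J+n\alpha)$ satisfies
\[
\int_\Omega\vartheta\ge-\frac{\pi}{2M}\int_0^1r=-o(\theta).
\]
The set $\Omega$ contains $J$ and has measure at most $a$. By Step 2, the integral of $\vartheta$ over its complement is at least $2ac\theta$. So $\int\vartheta>0$ for large $q$, which contradicts Step 1.
\end{proof}

\section{Absence of eigenvalues for every phase}\label{sec:gordon}

The first step below is the Wronskian method of \cite{JSi}, which Liu \cite{Liu1} applied to repetitions. The second step deals with the jump.

\begin{proposition}\label{prop:gordon}
Let $f$ be Lipschitz on $[0,1)$ and let $L(E)<\beta(\alpha)$. Then $E$ is not an eigenvalue of any $H(x)$.
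\end{proposition}

\begin{proof}
Fix $\Lambda\in(L(E),\beta(\alpha))$. By Lemma~\ref{lem:ldt}(a), $\|A_I\|\le Ce^{\Lambda|I|}$. Let $q=q_k$ run through a subsequence on which $\sigma=\|q\alpha\|$ satisfies $\sigma e^{\Lambda q}\to0$. Suppose that $\psi$ is a real normalized eigenfunction. Put $\varphi(n)=\psi(n+q)$ and $\Delta(n)=V(n+q)-V(n)$, so that $(H-E)\varphi=-\Delta\varphi$.

We have $|\Delta(n)|\le C\sigma$ unless $x+n\alpha$ lies in a certain half-open arc of length $\sigma$. In that case call $n$ a \emph{defect}. By \eqref{eq:cf}, defects are at least $q_{k+1}$ apart. The Wronskian $W(n)=\det(\vec\psi(n),\vec\varphi(n))$ satisfies
\[
|W(n+1)-W(n)|=|\Delta(n)\psi(n)\varphi(n)|,\qquad\sum_n|W(n)|\le2.
\]
If $n_1<n_2$ are consecutive defects, then $W$ varies by at most $C\sigma$ on $[n_1+1,n_2]$, and $|W|\le2/q_{k+1}\le4\sigma$ somewhere in this interval. Hence $|W(n)|\le C\sigma$ for all $n$.

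Use this at $n=-q$ and $n=0$, and recall that $\vec\varphi(-q)=\vec\psi(0)\neq0$ and $\vec\psi(\pm q)\to0$. We find numbers $a,b\to0$ such that $u=\psi-a\varphi$ and $v=\varphi-b\psi$ satisfy
\[
\vec u(-q)=O(\sigma),\qquad\vec v(0)=O(\sigma).
\]
At the opposite ends of the block,
\begin{equation}\label{eq:ends}
\vec u(0)\to\vec\psi(0),\qquad\vec v(-q)\to\vec\psi(0).
\end{equation}

There is at most one defect in $[-q,-1]$. Denote it by $-d$, and take $d=1$ if there is none. We have $(H-E)u=a\Delta\varphi$ and $(H-E)v=-\Delta\varphi$. Solving forward from $-q$ and backward from $0$, up to the site $-d$, gives
\[
|u(-d)|\le C\sigma e^{\Lambda(q-d)},\qquad|v(-d)|\le C\sigma e^{\Lambda d}.
\]
Since $(1-ab)\varphi=v+bu$, it follows that $|\varphi(-d)|\le C\sigma e^{\Lambda\max(d,q-d)}$. Now solve through the defect:
\[
\|\vec u(0)\|\le C\sigma e^{\Lambda q}+C|\varphi(-d)|e^{\Lambda d},\qquad
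\|\vec v(-q)\|\le C\sigma e^{\Lambda q}+C|\varphi(-d)|e^{\Lambda(q-d)}.
\]
The smaller of the two right sides is $O(\sigma e^{\Lambda q})$, which tends to zero. This contradicts \eqref{eq:ends}.
\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

\subsection{The transition}

\begin{proof}[Proof of Theorem~\ref{thm:ae} and the first part of Corollary~\ref{cor}]
The set $Z$ of energies that are not Lipschitz points has Lebesgue measure zero. By Proposition~\ref{prop:ac}, $\nu(Z)=0$, so $\chi_Z(H(x))=0$ for a.e.\ $x$. Outside $Z$ we have $\beta_*\le\beta(\alpha)$, and $L>0$ by Proposition~\ref{prop:pos}. Proposition~\ref{prop:loc} and Schnol's theorem give localization on $\{L>\beta(\alpha)\}$ for a.e.\ $x$. The rest is \cite[Corollary 1.2]{JK3}: for monotone $f$ and a.e.\ $x$, the set $\{0<L<\beta(\alpha)\}$ supports only singular continuous spectrum.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:interval} and the second part of Corollary~\ref{cor}]
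Take $X$ from Section~\ref{sec:dos}. Part (1) follows from Propositions \ref{prop:lip} and \ref{prop:pos}. By Proposition~\ref{prop:exc}, the finite set $X$ has zero spectral projection for every $x$. Outside $X$ we have $\beta_*\le\beta(\alpha)$, so Proposition~\ref{prop:loc} gives (2), and the corollary follows. If $f$ is anti-Lipschitz, we may take $G=(0,1)$, and then $X=\emptyset$ because $p_1=1$. The other case of (3) is in Proposition~\ref{prop:exc}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C1}]
Theorem~\ref{thm:interval} applies with $X=\emptyset$. So $\nu$ has a bounded, compactly supported density. By the Thouless formula, $L$ is continuous and tends to $\infty$ as $|E|\to\infty$. As $L>0$ everywhere, $\inf L>0$. Localization on $\{L>\beta(\alpha)\}$ is part of Theorem~\ref{thm:interval}, and Proposition~\ref{prop:gordon} excludes eigenvalues in $\{L<\beta(\alpha)\}$.

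It remains to exclude absolutely continuous spectrum. By Ishii--Pastur, there is $y\notin\Z+\alpha\Z$ for which $H(y)$ has none. For every $x$, the potential of $H(y)$ is a pointwise limit of translates of the potential of $H(x)$, toward both $+\infty$ and $-\infty$. Last and Simon \cite[Theorem 1.4]{LS} proved that the essential support of the absolutely continuous spectrum of a half-line operator is contained in that of each such limit. So neither half-line restriction of $H(x)$ has absolutely continuous spectrum, and hence $H(x)$ has none.
\end{proof}

\subsection{Arbitrary monotone functions}

\begin{proof}[Proof of Theorem~\ref{thm:all}]
(1) Here $\|q_k\alpha\|\ge c/q_k$. By \eqref{eq:logH}, $\beta_*(E)=0$ for every $E$, and Proposition~\ref{prop:loc} applies.

For (2) and (3) we use Gordon's lemma \cite{Gor}: a bounded potential has no eigenvalues if, for some $d_j\to\infty$,
\begin{equation}\label{eq:gordon}
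\max_{|n|\le d_j}|V(n+d_j)-V(n)|\le Ce^{-jd_j}\qquad\text{for all large }j.
\end{equation}

(2) Since $\liminf q_k\|q_k\alpha\|=0$, we can choose denominators $d_1<d_2<\cdots$ inductively so that the numbers
\[
\sigma_j=\|d_j\alpha\|,\qquad Q_0=1,\qquad Q_j=j2^jd_jQ_{j-1}
\]
satisfy $Q_j\sigma_j\le2^{-j}$ and $2/Q_{j+1}\le\sigma_j$. Put $\eps_1=1$ and $\eps_{j+1}=e^{-jd_j}$. Let $b_l$ be independent fair bits, and let $\zeta_j=\sum_{l>j}b_l/Q_l$. This random variable has no atoms and takes values in $[0,\sigma_j]$. Define
\[
f(x)=\lambda\sum_{j\ge1}\eps_j\,\mathbb E\,\frac{\lfloor Q_j(x+\zeta_j)\rfloor}{Q_j},\qquad0\le x<1.
\]
This function is bounded and continuous on $[0,1)$. For $0\le x<x+s<1$ we have $f(x+s)-f(x)\ge\omega(s)$, where $\omega$ is the increasing function
\[
\omega(s)=\tfrac12\lambda\eps_js\qquad\text{for }Q_j^{-1}\le s<Q_{j-1}^{-1}.
\]

Thus $H_n(x+s)\ge H_n(x)+\omega(s)$, up to a perturbation of rank $ns+o(n)$. Hence $N(t+\omega(s))\le N(t)+s$ for all $t$, and so $\nu_E(\omega(s))\le2s$ for all $E$. The Thouless formula gives
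\[
L(E)\ge\int_0^1\log\omega(s/2)\,ds\ge\log\frac\lambda4-1-2\sum_{j\ge1}\frac{jd_j}{Q_j}\ge\log\lambda-5.
\]
Choose $\lambda=e^{M+5}$.

We have $\zeta_l\in Q_j^{-1}\Z+[0,\sigma_j]$ for $l\le j$. So the first $j$ terms of $f$ are constant on every arc that avoids the closed $\sigma_j$-neighborhood of $Q_j^{-1}\Z$. The remaining terms sum to $O(e^{-jd_j})$. Let $p/d_j$ be the convergent with denominator $d_j$. For $|n|\le d_j$, both $x+n\alpha$ and $x+(n+d_j)\alpha$ lie within $2\sigma_j$ of $x+np/d_j$ on the circle, and $np/d_j\in Q_j^{-1}\Z$. Therefore the bound in \eqref{eq:gordon} holds whenever $\operatorname{dist}(x,Q_j^{-1}\Z)>3\sigma_j$. The other phases have measure at most $6\cdot2^{-j}$. By the Borel--Cantelli lemma, $H(x)$ has no eigenvalues for a.e.\ $x$. By Ishii--Pastur it is purely singular continuous for a.e.\ $x$.

(3) Choose denominators $d_j$ with $\sum_j3d_j\|d_j\alpha\|<1$. Let $U_j$ be the union, over $|n|\le d_j$, of the short closed arcs from $x_0+n\alpha$ to $x_0+(n+d_j)\alpha$. Its measure is at most $3d_j\|d_j\alpha\|$. By the Borel--Cantelli lemma, we can choose $x_0$ so that $0\notin U_j$ for all large $j$. The function $f(x)=\operatorname{Leb}\bigl([0,x]\setminus\bigcup_jU_j\bigr)$ is nonconstant, nondecreasing and Lipschitz on $[0,1)$. At the phase $x_0$, the left side of \eqref{eq:gordon} vanishes for all large $j$.
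\end{proof}

\appendix
\section{Large deviation estimates for determinants}

\begin{proof}[Proof of Lemma~\ref{lem:ldt}]
We split the determinant into small, middle and large factors, as in \cite{Kach,JK2}. The small factors are controlled by Lemma~\ref{lem:count} and an absorbing boundary condition.

Let $n=|I|$ and $M=H_I(x)-E+iB$, where $B$ is either $0$ or the projection onto the two endpoints of $I$. Let $s_1\le\dots\le s_n$ be the singular values of $M$, and put $g(s)=\log\min(\max(s,\Gamma^{-1}),\Gamma)$. Then
\[
\log|\det M|=\sum_jg(s_j)+\sum_j\log^+\frac{s_j}\Gamma-S,\qquad S=\int_0^{1/\Gamma}\#\{j:s_j\le s\}\frac{ds}s\ge0.
\]
Choose $\Gamma>1$ so large that each of the quantities
\[
\Bigl|\int g(|t-E|)\,d\nu(t)-L(E)\Bigr|,\qquad\frac3\Gamma,\qquad2\int_0^{1/\Gamma}\nu_E(s)\frac{ds}s
\]
is less than $\eps/8$. If $f$ is bounded, also take $\Gamma>\sup|f-E|$.

Since $B$ has rank at most two, Lemma~\ref{lem:mono} gives $\frac1n\sum_jg(s_j)\to\int g(|t-E|)\,d\nu(t)$, uniformly in $x$ and in the position of $I$. Since $M$ differs from the diagonal matrix $V-E$ by at most $3$ in norm, the second sum differs from $T(I)$ by at most $3n/\Gamma$. Hence, for all $x$ and $I$,
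\begin{equation}\label{eq:det}
\log|\det M|=T(I)+nL(E)-S+\mathcal E,\qquad|\mathcal E|\le\tfrac12\eps n+C_1.
\end{equation}

Each entry of $A_I$ is either $0$ or $\pm\det(H_{I'}-E)$ for a subinterval $I'\subset I$, and $T(I')\le T(I)$. So \eqref{eq:det} with $B=0$ proves (a).

For (b), let $B$ be the endpoint projection. Expanding the determinant in the two boundary terms expresses it through the four entries of $A_I$, so $|\det M|\le4\|A_I\|$. It remains to bound $S$.

There is a space of dimension $\#\{j:s_j\le s\}$ on which $\|Mw\|\le s\|w\|$. Its elements that vanish at both endpoints form a subspace of codimension at most two, and they satisfy $(H-E)w=Mw$. By Lemma~\ref{lem:count},
\[
\#\{j:s_j\le s\}\le3+2q\,\nu_E(s).
\]
Next, let $w$ be a unit vector with $\|Mw\|=s_1$. Then $\|Bw\|^2=|\im\langle w,Mw\rangle|\le s_1$. Extended by zero, $w$ is therefore an $(s_1+2\sqrt{s_1})$-quasimode supported in $I$. The hypothesis of (b) forces $s_1\ge e^{-2\eta q}/9$. With $\eta=\eps/48$ we obtain
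\[
S\le3\log(9e^{2\eta q})+\tfrac18\eps q\le\tfrac14\eps q+7.
\]
Together with \eqref{eq:det}, this proves (b) for large $q$.
\end{proof}

\end{document}
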